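\documentclass[reqno]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{condition}{Condition}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\cN}{\mathcal N}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\cF}{\mathcal F}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}
\title[The Lifetime of the Gross-Pitaevskii Approximation]{The Lifetime of the 3d Gross-Pitaevskii Approximation with Anisotropic Switchable Quadratic Traps and the Rigorous Derivation of the Truncated Wigner Ansatz}
\author{Claude}
\date{Autonomous unpublished manuscript}

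\begin{abstract}
We consider $N$ bosons in a 3d anisotropic switchable quadratic trap in the Gross-Pitaevskii scaling, on time intervals which grow with $N$. Along a regular solution of the Gross-Pitaevskii equation whose linearization grows at rate at most $\lambda$, we prove that the condensate survives until time $(1-o(1))\frac{\log N}{2\lambda}$, and for a power of $N$ if $\lambda=0$. For an unstable stationary state with one or two leading directions, we prove that complete condensation is lost at time $\frac{\log N}{2\lambda}+O(1)$, and we determine the dynamics through this transition. The marginal densities are averages of Gross-Pitaevskii solutions whose initial data carry a random perturbation of size $N^{-1/2}$. The perturbation is Gaussian for factorized data. The result applies to the doubly quantized vortex.
\end{abstract}
\maketitle

\section{Introduction}

Many experiments on Bose-Einstein condensation (BEC) take the gas out of its ground state, by switching the trap or by imprinting a phase, and then follow it for many trap periods. They are interpreted through the Gross-Pitaevskii (GP) equation. X. Chen \cite{Chen} modeled the switch by time dependent anisotropic quadratic potentials and derived the 2d equation from the many body dynamics on a fixed short time interval. Castin and Dum \cite{CD} had predicted that such a description cannot last in general: an instability of the GP equation amplifies quantum fluctuations until they deplete the condensate. Past that time, physicists use the truncated Wigner ansatz \cite{SLC,Steel}, in which one adds noise of size $N^{-1/2}$ to the initial datum, solves the GP equation, and averages. We study how long the GP equation is valid and what replaces it.

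The $N$-body wave function $\Psi_N(t)\in L^2_{sym}(\mathbb R^{3N})$ solves
\begin{equation}\label{eq:N}
i\partial_t\Psi_N=H\Psi_N,\qquad H=\sum_{j=1}^Nh_{x_j}(t)+\sum_{i<j}V_N(x_i-x_j),
\end{equation}
where
\[
h(t)=\frac12\Big(-\triangle+\sum_{l=1}^3\eta_l(t)x_l^2\Big),\qquad V_N(x)=N^2V(Nx).
\]
This is the GP scaling, $\beta=1$ in the notation of \cite{Chen}. We assume the following.

\begin{condition}
$V\in C_c^\infty(\mathbb R^3)$ is radial and nonnegative.
\end{condition}
\begin{condition}
The switch functions $\eta_l\in C^1([0,\infty))$ are positive, and $\dot\eta_l$ is supported in a bounded interval $[0,T_0]$.
\end{condition}

Let $f=1-\omega$ solve $(-\triangle+V)f=0$ with $f\to1$ at infinity. Then $g=\int Vf$ is $4\pi$ times the scattering length. The GP equation is
\begin{equation}\label{eq:GP}
i\partial_t\phi=h_\phi\phi,\qquad h_\phi=h+g|\phi|^2,\qquad\|\phi\|_2=1,
\end{equation}
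with energy $E(\phi)=\la\phi,h\phi\ra+\frac g2\int|\phi|^4$. Let $\Sigma^n$ be the domain of $(-\triangle+|x|^2)^{n/2}$. Equation \ref{eq:GP} is globally well-posed in $\Sigma^n$ for every integer $n\geqslant1$, with bounds which are uniform on bounded sets of data and times \cite{Carles}. Write $q=1-|\phi\ra\la\phi|$. The linearization of \ref{eq:GP} at fixed mass and modulo phase is
\begin{equation}\label{eq:lin}
\partial_tv=\cL v:=-i\big(h_\phi v+gq(|\phi|^2v+\phi^2\bar v)\big),\qquad v\perp\phi .
\end{equation}

We denote by $\gamma_N^{(k)}$ the $k$-particle marginal density of $\Psi_N$. Let $\cF$ be the bosonic Fock space over $\phi^\perp$. Following \cite{LNSS}, put
\[
\iota_N\Phi=\sum_{n\leqslant N}\frac{a^*(\phi)^{N-n}}{\sqrt{(N-n)!}}\Phi^{(n)},\qquad\Phi\in\cF .
\]
\begin{definition}
The initial data are a condensate in $\phi$ with fluctuation vector $\Phi$ if $\|\Phi\|=1$ and $\|\Psi_N(0)-\iota_N\Phi\|\to0$.
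\end{definition}
The factorized state $\phi^{\otimes N}$ corresponds to the vacuum. No assumption is made on the energy.

Our main theorem concerns the period after the switch, so the trap is constant. Let $\phi$ be a normalized Schwartz solution of $h_\phi\phi=\mu\phi$. We replace $h$ by $h-\mu$, which only changes phases. Then $\phi$ solves \ref{eq:GP} for all times. The operator $\cL$ is real linear, and its eigenvalues are by definition those of its complexification. Let $\lambda$ be the supremum of their real parts.

\begin{condition}\label{C:unstable}
$\lambda>0$, and the eigenvalues with real part $\lambda$ are semisimple with total multiplicity $m\in\{1,2\}$.
\end{condition}

This covers a simple real eigenvalue and a simple conjugate pair. Let $v_1,\dots,v_m$ be a basis of the corresponding real invariant subspace of $\cL$. Let $p_1,\dots,p_m$ be the basis of the corresponding subspace of the transpose of $\cL$ for which $2\re\la p_i,v_j\ra=\delta_{ij}$. The operators $F_i=a(p_i)+a^*(p_i)$ on $\cF$ commute (Section \ref{S:flow}). Let $\nu$ be their joint law in the state $\Phi$. For factorized data, $\nu$ is the centered Gaussian on $\mathbb R^m$ with covariance $\re\la p_i,p_j\ra$.

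\begin{theorem}\label{T:main}
Assume Condition \ref{C:unstable}, and let the initial data be a condensate in $\phi$ with any fluctuation vector. For $\xi\in\mathbb R^m$ let $\phi^\xi_t$ solve equation \ref{eq:GP} with
\[
\phi_0^\xi=\frac{\phi+N^{-1/2}\sum\xi_iv_i}{\|\phi+N^{-1/2}\sum\xi_iv_i\|_2},\qquad\text{and let}\quad T_N=\frac{\log N}{2\lambda}.
\]
Then for every $k\geqslant1$ and $S\in\mathbb R$,
\begin{equation}\label{eq:TW}
\lim_{N\to\infty}\ \sup_{0\leqslant t\leqslant T_N+S}\Tr\Big|\gamma_N^{(k)}(t)-\int|\phi_t^\xi\ra\la\phi_t^\xi|^{\otimes k}d\nu(\xi)\Big|=0.
\end{equation}
In particular, $\gamma_N^{(1)}(t_N)\to|\phi\ra\la\phi|$ if $t_N-T_N\to-\infty$. If $t_N-T_N$ is bounded, then $\limsup_N\|\gamma_N^{(1)}(t_N)\|_{op}<1$, so there is no complete condensation in any one-particle state.
\end{theorem}

\begin{example}\label{Ex}
Let $\eta_1=\eta_2=1$, let $\eta_3>0$ be constant, and let $\phi$ be the doubly quantized vortex, that is, the stationary state bifurcating from $(x_1+ix_2)^2$ times the ground state of $h$. For small $g>0$, Condition \ref{C:unstable} holds with $m=2$ and
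\[
\lambda=\frac{\sqrt{47}}{64}\,\frac{\eta_3^{1/4}}{(2\pi)^{3/2}}\,g+o(g).
\]
We verify this in the appendix. The instability is known at the level of the GP equation \cite{GGT,Pu}, and the splitting of such a vortex was observed in \cite{Shin}.
\end{example}

The lower bound on the lifetime also holds for moving condensates in switched traps.

\begin{theorem}\label{T:life}
Let $\phi_t$ solve equation \ref{eq:GP} and let $\lambda\geqslant0$. Suppose that for every $n\geqslant1$ there are $C,d$ such that, for all $s,t\geqslant0$ and all solutions of \ref{eq:lin},
\begin{equation}\label{eq:hyp}
\|\phi_t\|_{\Sigma^n}\leqslant C(1+t)^d,\qquad\|v_t\|_{\Sigma^n}\leqslant C(1+s+t)^de^{\lambda|t-s|}\|v_s\|_{\Sigma^n}.
\end{equation}
Then there is $d_0$ with the following property. If the initial data are a condensate in $\phi_0$ and $(1+t_N)^{d_0}e^{2\lambda t_N}=o(N)$, then for every $k$
\[
\sup_{0\leqslant t\leqslant t_N}\Tr\big|\gamma_N^{(k)}(t)-|\phi_t\ra\la\phi_t|^{\otimes k}\big|\to0.
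\]
\end{theorem}

\begin{remark}
Every stationary state satisfies \ref{eq:hyp} with the spectral $\lambda$ defined above (Lemma \ref{L:semi}). So a spectrally stable stationary condensate survives for a power of $N$, even if it is not a local minimizer of the energy. Theorem \ref{T:main} shows that the exponent $2\lambda$ in Theorem \ref{T:life} is optimal.
\end{remark}

At fixed time the 3d GP equation was derived by Erd\"os, Schlein and Yau \cite{ESY}, and with time dependent external fields by Pickl \cite{Pickl}. The method of \cite{Chen} was carried to a 3d quadratic trap, for $\beta\leqslant2/7$, in \cite{Chen3d}. Quantitative estimates are due to Benedikter, de Oliveira and Schlein \cite{BdOS} and to Brennecke and Schlein \cite{BS}; see also \cite{BK}. Caraci, Oldenburg and Schlein \cite{COS} described the fluctuations. The bound of \cite{BS} is doubly exponential in time and reaches times of order $\log\log N$. For softer scalings and dispersing solutions there are bounds which are uniform in time \cite{DL}. In finite dimensions, the spreading of a wave packet along an unstable manifold at logarithmic times is known \cite{DBR}. We are not aware of an earlier result which locates the breakdown of the GP approximation for equation \ref{eq:N}, or which describes its solution once a condensate has been depleted by a finite fraction.

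\subsection{Main Auxiliary Theorems}

Fix a Schwartz solution $\phi=\phi_t$ of \ref{eq:GP}. We use the bosonic operators $a_x$ and $a(p)=\int\bar p\,a_x$, and all estimates are for $N$-particle vectors. Set $f_N=f(N\cdot)$, $\omega_N=\omega(N\cdot)$ and
\begin{gather*}
a_0=a(\phi),\qquad P=a_0^2/N,\qquad\psi_x=a_x-\phi(x)a_0,\qquad\cN=\int\psi_x^*\psi_x=N-a_0^*a_0,\\
U=NV_Nf_N,\qquad w(x,y)=N\omega_N(x-y)\phi(x)\phi(y).
\end{gather*}
Thus $\psi(p)=a(qp)$ and $\int U=g$. For a kernel we write $w_x=w(x,\cdot)$. The operators
\begin{align}
b_x&=\psi_x+\psi^*(w_x)P,\notag\\
\Pi_{xy}&=a_xa_y-Nf_N(x-y)\phi(x)\phi(y)P\label{eq:Pi}\\
&=\psi_x\psi_y+(\phi(x)\psi_y+\phi(y)\psi_x)a_0+w(x,y)P\notag
\end{align}
measure the deviation from a correlated condensate. We define
\[
\cE=1+\int\la x\ra^2\psi_x^*\psi_x+\int\nabla b_x^*\cdot\nabla b_x+\iint V_N(x-y)\Pi_{xy}^*\Pi_{xy}
\]
and the norms $\|\Psi\|_0^2=\la\Psi,(\cN+1)\Psi\ra$ and $\|\Psi\|_1^2=\la\Psi,\cE\Psi\ra$.

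The fluctuation fields are
\[
Y(p)=N^{-1/2}a_0^*\psi(p),\qquad Z(p)=Y(p)+Y(p)^*.
\]
They need a correction at short distances. Let $0\leqslant\chi\leqslant1$ be a smooth radial cutoff equal to $1$ on the unit ball, and put
\begin{gather*}
\sigma(p)=\tfrac12(p\otimes\phi+\phi\otimes p),\qquad\kappa(p)=\chi\big(\tfrac{x-y}\ell\big)N\omega_N(x-y)\sigma(p),\\
K(\kappa)=\iint\bar\kappa\,\psi_x\psi_y,\qquad G(p)=N^{-1/2}P^*K(\kappa(p)).
\end{gather*}
Since $\|\kappa(\phi)\|_2^2\leqslant C\ell\|\phi\|_\infty^2$, we can fix $\ell\leqslant1$ so that $\|\kappa(\phi)\|_2\leqslant\frac14$ on the time interval considered. We take $N$ so large that $V_N$ is supported in $|x|\leqslant\ell$. The corrected fields and the relative energy are
\begin{gather*}
X(p)=Z(p)-G(qp)-G(qp)^*,\qquad X_0=N^{-1/2}\cN+G(\phi)+G(\phi)^*,\\
\cH=H-NE(\phi)-\sqrt NX(r),\qquad r=qh_\phi\phi .
\end{gather*}

Constants are independent of $N$. They depend polynomially on $\ell^{-1}$ and on one norm $\|\phi\|_{\Sigma^n}$. An estimate which is linear in a test function $p(t)$ carries a factor $|p|_*=\|p\|_{\Sigma^n}+\|\dot p\|_{\Sigma^n}$. Here $n$ is a fixed large integer. Let $e_1,e_2,\dots$ list the Hermite functions and their multiples by $i$, ordered by energy.

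\begin{theorem}\label{T:energy}(Coercivity)
With $c>0$ depending only on the trap,
\begin{equation}\label{eq:coer}
c\,\cE-C(\cN+1)\leqslant\cH\leqslant C\cE .
\end{equation}
For each $\delta\in(0,1)$ there is $M\leqslant(C/\delta)^{n_1}$, where $n_1$ is an absolute constant, such that
\begin{equation}\label{eq:low}
\cN+1\leqslant\delta\cE+(C/\delta)^{n_1}\Big(1+X_0^2+\sum_{j\leqslant M}X(e_j)^2\Big).
\end{equation}
\end{theorem}

Write $DO=\partial_tO+i[H,O]$. We call an operator a \emph{remainder}, and denote it by $\cR$, if
\[
|\la\Phi,\cR\Psi\ra|\leqslant CN^{-1/2}\big(\|\Phi\|_0\|\Psi\|_1+\|\Phi\|_1\|\Psi\|_0\big).
\]
The transpose of $\cL$ with respect to $\re\la\cdot,\cdot\ra$ is
\[
\cM p=ih_\phi p+igq(|\phi|^2p-\phi^2\bar p).
\]
Notice that $v$ solves \ref{eq:lin} if and only if $p=iv$ solves $\dot p+\cM p=0$.

\begin{theorem}\label{T:field}(Equation of the fluctuation fields)
If $p(t)\perp\phi_t$, then
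\begin{equation}\label{eq:field}
DX(p)=Z(\dot p+\cM p)+\cR,\qquad DX_0=\cR .
\end{equation}
Moreover,
\begin{equation}\label{eq:DH}
|\la\Psi,D\cH\,\Psi\ra|\leqslant C|\dot\eta|\,\|\Psi\|_1^2+C|r|_*\|\Psi\|_0\|\Psi\|_1 .
\end{equation}
\end{theorem}

Theorem \ref{T:field} plays the part which the collapsing estimates play in \cite{Chen}. It holds at every level of depletion, and its linear term is exactly the linearized GP operator.

Several tools come from earlier work. The completion of squares behind \ref{eq:coer} follows \cite{BK,Brooks,NNRT}, and we do not regard that estimate as new. Adding a short-range corrector to an observable is an idea of Pickl \cite{Pickl}. Lemma \ref{L:flow} is a standard instability argument, as in \cite{GS}. Step 4 of Section \ref{S:main} is a version of Putnam's theorem on ranges of normal operators \cite{Putnam}.

\subsection{Organization of the Paper}

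We prove Theorems \ref{T:energy} and \ref{T:field} in Sections \ref{S:energy} and \ref{S:field}. In Section \ref{S:ric} we show how to absorb the remainders without losing the growth rate. This gives Theorem \ref{T:life} in Section \ref{S:life}. Section \ref{S:flow} collects facts about the GP flow, and Section \ref{S:main} proves Theorem \ref{T:main}. The appendix treats Example \ref{Ex}.

\section{Proof of Theorem \ref{T:energy} / Coercivity}\label{S:energy}

We use $0\leqslant\cN\leqslant N$, $\|P\|\leqslant1$ and the standard bounds
\[
\|\psi^\#(p)\Psi\|\leqslant\|p\|_2\|\Psi\|_0,\qquad\|K(\kappa)^\#\Psi\|\leqslant\|\kappa\|_2\|(\cN+2)\Psi\|,
\]
where $\#$ stands for the operator or its adjoint. We write $O(\cN+1)$ for an operator $O$ which changes $\cN$ by a bounded amount and satisfies $\|O\Psi\|\leqslant C\|(\cN+1)\Psi\|$. Decomposition into eigenspaces of $\cN$ then gives $|\la\Phi,O\Psi\ra|\leqslant C\|\Phi\|_0\|\Psi\|_0$. In particular $G(p)=N^{-1/2}O(\cN+1)$ is a remainder. On $N$-particle vectors $a_0^*P=a_0-N^{-1}(\cN+1)a_0$, so
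\begin{equation}\label{eq:a0}
P^*a_0\psi(p)=a_0^*\psi(p)+O(\cN+1),\qquad NP^*P=N+O(\cN+1).
\end{equation}
We have $-\triangle(N\omega_N)=U$, $N\omega_N\leqslant C|x|^{-1}$ and $N|\nabla\omega_N|\leqslant C|x|^{-2}$. If $\sigma$ is a symmetric Schwartz kernel, then $(\nabla_x-\nabla_y)\sigma$ vanishes on the diagonal. Hence
\begin{equation}\label{eq:ker}
-\tfrac12(\triangle_x+\triangle_y)\big(N\omega_N(x-y)\sigma\big)=U(x-y)\sigma+O_{L^2(\mathbb R^6)}(1).
\end{equation}
The same holds with the cutoff $\chi(\frac{x-y}\ell)$ inserted on the left.

Abbreviate $\phi\phi=\phi(x)\phi(y)$. By \ref{eq:Pi}, the interaction energy equals
\begin{align*}
&\frac12\iint V_N\Pi^*\Pi+\re\iint U\overline{\phi\phi}\,P^*a_xa_y-\frac N2P^*P\iint Uf_N|\phi\phi|^2\\
&=\frac12\iint V_N\Pi^*\Pi+NP^*P\iint U\Big(1-\frac{f_N}2\Big)|\phi\phi|^2\\
&\qquad+2\re P^*a_0\psi\big((U*|\phi|^2)\phi\big)+\re P^*K(U\phi\phi).
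\end{align*}
On the other hand,
\[
\int\nabla b^*\nabla b=\int\nabla\psi^*\nabla\psi+2\re P^*K(-\triangle_xw)+\int P^*\psi(\nabla_xw_x)\psi^*(\nabla_xw_x)P\,dx .
\]
By the Schur test, $\nabla_xw$ is the kernel of a uniformly bounded operator. After normal ordering, the last term is therefore $\|\nabla_xw\|_2^2P^*P+O(\cN+1)$. Since $K$ only sees the symmetric part of a kernel, \ref{eq:ker} gives
\[
\frac12\int\nabla\psi^*\nabla\psi+\re P^*K(U\phi\phi)=\frac12\int\nabla b^*\nabla b-\frac N2P^*P\iint U\omega_N|\phi\phi|^2+O(\cN+1).
\]
The one-body part of $H$ is $\la\phi,h\phi\ra a_0^*a_0+2\re a_0^*\psi(h\phi)+\int\psi^*h\psi$. We add up and use $f_N+\omega_N=1$, formula \ref{eq:a0} and $U*|\phi|^2=g|\phi|^2+O(N^{-2})$. The result is
\begin{multline*}
H-NE(\phi)-\sqrt NZ(r)\\=\frac12\int\Big(\nabla b^*\nabla b+\sum_l\eta_lx_l^2\psi^*\psi\Big)+\frac12\iint V_N\Pi^*\Pi+O(\cN+1).
\end{multline*}
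As $\sqrt N(X(r)-Z(r))=O(\cN+1)$, this proves \ref{eq:coer}.

For \ref{eq:low}, write $\cN=\sum_e\psi(e)^*\psi(e)$, summed over the Hermite functions. Consider first those of energy above $\Lambda$, and insert $\psi_x=b_x-\psi^*(w_x)P$. The terms with $b$ contribute at most $C\Lambda^{-1}\cE$. To treat the others, cut $w$ at $|x-y|\sim\Lambda^{-1/2}$. The inner part has $L^2$ norm $O(\Lambda^{-1/4})$ and the outer part has $\Sigma^1$ norm $O(\Lambda^{1/4})$. So they contribute at most $C\Lambda^{-1/2}(\cN+1)$. For the remaining Hermite functions we use
\[
\psi(e)^*\psi(e)=Y(e)^*Y(e)+N^{-1}\psi(e)^*\cN\psi(e),\qquad2Y(e)=Z(e)+iZ(ie).
\]
The second terms add up to at most $\cN^2/N$, and replacing $Z$ by $X$ costs a multiple of $(\cN+1)^2/N$. Finally, our choice of $\ell$ gives
\begin{equation}\label{eq:X0}
N^{-1/2}\|\cN\Psi\|\leqslant2\|X_0\Psi\|+2\|\Psi\|.
\end{equation}
Taking $\Lambda=(C/\delta)^2$ finishes the proof.

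\section{Proof of Theorem \ref{T:field} / The Fluctuation Fields}\label{S:field}

We have $[a_x,H]=h_\phi a_x+J_x$, where by \ref{eq:Pi}
\begin{align*}
J_x&=\int V_N(x-z)a_z^*a_za_x\,dz-g|\phi(x)|^2a_x=\int V_N(x-z)a_z^*\Pi_{xz}\,dz+L_x,\\
L_x&=\phi(x)\psi^*\big(U(x-\cdot)\phi\big)P-g|\phi(x)|^2\psi_x+\phi(x)\big[(U*|\phi|^2)(x)a_0^*P-g|\phi(x)|^2a_0\big].
\end{align*}
The bracket is $N^{-1/2}O(\cN+1)$. With $J(p)=\int\bar pJ_x$, it follows that
\begin{equation}\label{eq:Da}
Da(p)=a(\dot p+ih_\phi p)-iJ(p),\qquad Da_0=-iJ(\phi).
\end{equation}
Since $\int V_N=O(N^{-1})$, the Cauchy-Schwarz inequality gives
\begin{align}
\Big|\iint\bar p(x)V_N(x-z)\la\psi_z\Phi,\Pi_{xz}\Psi\ra\Big|&\leqslant CN^{-1/2}\|\Phi\|_0\|\Psi\|_1,\label{eq:CS1}\\
\sqrt N\Big\|\iint\tau V_N\Pi_{xy}\Psi\Big\|+\Big\|\iint\tau V_Na_xa_y\Psi\Big\|&\leqslant C\|\Psi\|_1\label{eq:CS2}
\end{align}
whenever $|\tau(x,y)|\leqslant C\la x\ra^{-2}$. Splitting $a_z^*=\overline{\phi(z)}a_0^*+\psi_z^*$, we deduce
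\begin{equation}\label{eq:J}
\|J(p)\Psi\|\leqslant C\|\Psi\|_1.
\end{equation}

\begin{lemma}\label{L:key}
For every Schwartz $p(t)$, orthogonal to $\phi_t$ or not,
\[
N^{-1/2}a_0^*J(p)=iDG(p)+gY(|\phi|^2p)+gY(\phi^2\bar p)^*+\cR .
\]
\end{lemma}

\begin{proof}
Write $\sigma=\sigma(p)$, $\kappa=\kappa(p)$ and $\mathcal T=\sqrt NP^*\iint\bar\sigma V_N\Pi_{xy}$. The same splitting, with \ref{eq:CS1} and \ref{eq:a0}, gives
\[
N^{-1/2}a_0^*J(p)=\mathcal T-gY(|\phi|^2p)+gY(\phi^2\bar p)^*+\cR .
\]
So we have to show that
\begin{equation}\label{eq:DG}
iDG(p)=\mathcal T-2gY(|\phi|^2p)+\cR .
\end{equation}

First let $D$ fall on $P^*$. We have $iDP=N^{-1}\big(2a_0J(\phi)-\iint\overline{\phi\phi}V_Na_xa_y\big)$. Hence $\|(DP)\Phi\|\leqslant CN^{-1/2}\|\Phi\|_1$ by \ref{eq:CS2} and \ref{eq:J}. As $\|K(\kappa)\Psi\|\leqslant C\sqrt N\|\Psi\|_0$, this contribution is a remainder.

Next let $\kappa'=(q\otimes q)\kappa$, so that $K(\kappa)=\iint\overline{\kappa'}a_xa_y$. Because $i\partial_tq=[h_\phi,q]$, the projection $q\otimes q$ commutes with $\mathfrak d=-i\partial_t+h_\phi\otimes1+1\otimes h_\phi$. Therefore
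\begin{equation}\label{eq:DK}
iDK(\kappa)=K(\mathfrak d\kappa)+\iint\overline{\kappa'}V_Na_xa_y+2\int J_x\,a(\kappa'_x)\,dx .
\end{equation}
We multiply by $N^{-1/2}P^*$ and examine the three terms, beginning with the last.

The operator $a(\kappa'_x)$ commutes with $\Pi_{xz}$, and $\sup_x\|\kappa_x'\|_2\leqslant C$. So
\begin{multline*}
\Big|\iint V_N(x-z)\la a^*(\kappa_x')a_zP\Phi,\Pi_{xz}\Psi\ra\Big|\\
\leqslant C\Big(\frac1N\int\|a_zP\Phi\|_0^2\,dz\Big)^{1/2}\|\Psi\|_1\leqslant C\|\Phi\|_0\|\Psi\|_1 .
\end{multline*}
Each of the three parts of $\int L_xa(\kappa'_x)dx$ is bounded by $C\|\Phi\|_0\|\Psi\|_0$ as a form. For the first part one moves $\psi^*$ onto $\Phi$ and uses $\|U\|_1=g$. Thus the last term of \ref{eq:DK} yields a remainder.

In the second term, $|\kappa-\kappa'|\leqslant C\la x\ra^{-2}$, so by \ref{eq:CS2} we may replace $\kappa'$ by $\kappa$. In the first term, \ref{eq:ker} lets us replace $\mathfrak d\kappa$ by $U\sigma$. We arrive at
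\[
iDG(p)=\sqrt NP^*\iint\bar\sigma V_N\big(f_N\psi_x\psi_y+\omega_Na_xa_y\big)+\cR .
\]
The two expressions for $\Pi$ in \ref{eq:Pi} give the exact cancellation
\[
f_N\psi_x\psi_y+\omega_Na_xa_y=\Pi_{xy}-f_N\big(\phi(x)\psi_y+\phi(y)\psi_x\big)a_0 .
\]
The first term produces $\mathcal T$. The second produces $-2gN^{-1/2}P^*a_0\psi(|\phi|^2p)+\cR$. With \ref{eq:a0} this is \ref{eq:DG}.
\end{proof}

If $p\perp\phi$, then also $\dot p+ih_\phi p\perp\phi$, and \ref{eq:Da} gives
\[
DY(p)=Y(\dot p+ih_\phi p)-iN^{-1/2}a_0^*J(p)+iN^{-1/2}J(\phi)^*\psi(p).
\]
The last term is a remainder by \ref{eq:J}. We insert Lemma \ref{L:key} and add the adjoint. Since $Y$ is antilinear, this gives the first equation in \ref{eq:field}.

Likewise $D(N^{-1/2}\cN)$ is $iN^{-1/2}a_0^*J(\phi)$ plus its adjoint. For $p=\phi$ the linear terms in Lemma \ref{L:key} add up to the self-adjoint operator $gZ(|\phi|^2\phi)$, so they cancel. Hence $DX_0=\cR$.

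Finally, $\partial_t|\phi|^2=-i(\bar\phi r-\phi\bar r)$, and differentiating $r$ gives $q(\dot r+\cM r)=q\dot h\phi$. Also $\frac d{dt}E(\phi)=\la\phi,\dot h\phi\ra$. Consequently
\[
D\cH=\int\psi^*\dot h\psi-\la\phi,\dot h\phi\ra\cN+\sqrt N\,\cR,
\]
with a remainder which is linear in $r$. This proves \ref{eq:DH}.

\section{An Operator Riccati Inequality / Preparation for Theorems \ref{T:main} and \ref{T:life}}\label{S:ric}

By a \emph{field} we mean $X_0$ or some $X(p(t))$. Each field is $\sqrt N$ times a sum of averages of uniformly bounded one-body and two-body operators. Hence any fields $X,X'$ satisfy
\begin{equation}\label{eq:triv}
\|X\Psi\|\leqslant C\|\Psi\|_0,\qquad\|\partial_tX\|\leqslant C\sqrt N,\qquad\|[X,X']\|\leqslant C .
\end{equation}
For fixed $N$ the fields preserve the domain of $H$, which does not depend on $t$. This justifies the calculations below.

We consider operators
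\[
A=\beta\cH+\beta'+\sum_\alpha\beta_\alpha X_\alpha^2,
\]
where the weights are real functions of time and the sum may be an integral. Let $D^\flat A$ be what is left of $DA$ when the remainders in \ref{eq:field} are deleted from each $DX_\alpha$. The term $\beta D\cH$ is kept in full. Since $X(p)-Z(p)$ is a remainder, we may write the linear terms with either $X$ or $Z$. We say that $A$ has \emph{size} $\Lambda\geqslant1$ if $A\geqslant\cE/\Lambda$ and if the total weight, the norms $|p_\alpha|_*$ and $\|\phi\|_{\Sigma^n}$, and $\ell^{-1}$ are all at most $\Lambda$.

\begin{lemma}\label{L:err}
There is an absolute $n_0\geqslant1$ such that, if $A$ has size $\Lambda$, then for all $\rho>0$
\[
DA\leqslant D^\flat A+\big(\rho+C\Lambda^{n_0}N^{-1/4}\big)A+\frac{C\Lambda^{n_0}}{\rho N}A^2 .
\]
\end{lemma}

\begin{proof}
Here $\lesssim$ allows fixed powers of $\Lambda$. Let $X$ be one of the fields. From $i[H,X]=DX-\partial_tX$, formula \ref{eq:field} and \ref{eq:triv}, we get
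\[
|\la\Phi,[A,X]\Psi\ra|\lesssim\|\Phi\|_1\|\Psi\|_1+\sqrt N\|\Phi\|\|\Psi\|.
\]
Take $\Phi=X\Psi$. Then
\[
\|\Phi\|_1^2\lesssim\la X\Phi,A\Psi\ra+\la\Phi,[A,X]\Psi\ra\lesssim\|\Phi\|_1\big(\|A\Psi\|+\|\Psi\|_1\big)+\sqrt N\|\Psi\|_1^2 .
\]
So $\|X\Psi\|_1\lesssim\|A\Psi\|+N^{1/4}\|\Psi\|_1$. Each deleted term therefore satisfies
\[
|\la X\Psi,\cR\Psi\ra|\lesssim N^{-1/2}\|A\Psi\|\|A^{1/2}\Psi\|+N^{-1/4}\|A^{1/2}\Psi\|^2 ,
\]
and the lemma follows.
\end{proof}

Bounding $A^2/N$ by a multiple of $A$ would spoil the growth rate. We use a concave function of $A$ instead. Below, $\la\cdot\ra_t$ is the expectation in a solution of \ref{eq:N}.

\begin{lemma}\label{L:ric}
Suppose $A\geqslant\cE/\Lambda$ and $DA\leqslant\alpha A+A^2/\zeta$, where $\Lambda,\alpha,\zeta$ are positive functions of time. If $s(t)>0$ satisfies $\dot s+s^2/\zeta\leqslant\alpha s$, then
\[
\la\cN\ra_t\leqslant\Big(\Lambda(t)+\frac N{s(t)}\Big)e^{\int_0^t\alpha}\la A\ra_0 .
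\]
\end{lemma}

\begin{proof}
Let $W=(A+s)^{-1}$ and $I=sAW=s-s^2W$. Since $DW=-W(DA+\dot s)W$,
\[
DI=W\big(\dot sA^2+s^2DA\big)W\leqslant\alpha s\,W(A^2+sA)W=\alpha I .
\]
So $\la I\ra_t\leqslant e^{\int_0^t\alpha}\la A\ra_0$. The function $x\mapsto sx/(x+s)$ is operator monotone, $A\geqslant\cN/\Lambda$ and $\cN\leqslant N$. Hence $I\geqslant s\cN/(\Lambda s+N)$.
\end{proof}

A factorized state has $\la\cE\ra$ of order $N$. The next lemma repairs this at a small cost in norm. Let $\cF_0\subset\cF$ be spanned by finite symmetric products of Schwartz functions in $\phi^\perp$.

\begin{lemma}\label{L:data}
For $\Phi\in\cF_0$ and $\delta>0$ there are vectors $\Psi_N^\delta$ such that
\[
\|(\cN+1)(\Psi_N^\delta-\iota_N\Phi)\|\leqslant\delta,\qquad\limsup_N\|\Psi_N^\delta\|_1<\infty .
\]
\end{lemma}

\begin{proof}
Let $w'=(q\otimes q)\big(\chi(\frac{x-y}{\ell'})w\big)$, so that $\|w'\|_2\leqslant C\sqrt{\ell'}$. Put $\Gamma=\frac12K(w')^*P$ and $\Psi=e^{-\Gamma}\iota_N\Phi$. The operator $\Gamma$ raises $\cN$ by $2$ and has norm at most $\|w'\|_2(j+2)$ on $\{\cN=j\}$. For small $\ell'$ the exponential series thus converges geometrically, with any power of $\cN$ as a weight and uniformly in $N$. This gives the first bound.

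The commutator $[\psi_x,\Gamma]=\psi^*(w'_x)P$ commutes with $\Gamma$. So
\begin{equation}\label{eq:trial}
\psi_x\Psi=e^{-\Gamma}\psi_x\iota_N\Phi-\psi^*(w'_x)P\Psi .
\end{equation}
This bounds $\int\la x\ra^2\|\psi_x\Psi\|^2$. It also bounds $\int\|\nabla b_x\Psi\|^2$, because $w-w'$ is bounded in $H^1$ uniformly in $N$. Applying \ref{eq:trial} twice, we find that $\psi_x\psi_y\Psi+w'(x,y)P\Psi$ has norm at most $C\la x\ra^{-2}$. The function $w-w'$ obeys the same pointwise bound. So \ref{eq:Pi} gives $\iint V_N\|\Pi_{xy}\Psi\|^2\leqslant C+C\|\Psi\|_0^2$.
\end{proof}

We also record how $\cN$ controls observables. Let $o$ be a bounded operator on $L^2_{sym}(\mathbb R^{3k})$, and let $O$ be its average over all $k$-element sets of particles. Then $\la\Psi,O\Psi\ra=\Tr o\gamma^{(k)}$, and
\begin{equation}\label{eq:obs}
\big\|\big(O-\la\phi^{\otimes k},o\,\phi^{\otimes k}\ra\big)\Psi\big\|\leqslant C_k\|o\|N^{-1/2}\|\Psi\|_0 .
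\end{equation}
Indeed, the operator on the left changes $\cN$ by at most $k$. Its form is bounded by $C_k\|o\|N^{-1/2}(\|\Phi\|_0\|\Psi\|+\|\Phi\|\|\Psi\|_0)$, since each nonzero term contains a factor $q$ on one side.

\section{Proof of Theorem \ref{T:life} / The Lifetime after a Switch}\label{S:life}

We prove that every solution of \ref{eq:N} satisfies
\begin{equation}\label{eq:growth}
\la\cN\ra_t\leqslant C(1+t)^{d_0}e^{2\lambda t}\la\cE\ra_0\qquad\text{for all }t\geqslant0\text{ and all }N.
\end{equation}
Theorem \ref{T:life} follows from this estimate, Lemma \ref{L:data}, formula \ref{eq:obs}, the density of $\cF_0$ and the unitarity of the evolution.

Fix $T\geqslant1$ and work on $[0,T]$. We call a quantity \emph{moderate} if it is bounded by $CT^d$ with $C,d$ independent of $T$ and $N$. By \ref{eq:hyp}, $\ell^{-1}$ and the constants in Theorems \ref{T:energy} and \ref{T:field} are moderate. Since $\cN\leqslant N$, we may assume that $N$ exceeds any given moderate quantity.

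Put $S_M=1+X_0^2+\sum_{j\leqslant M}X(e_j)^2$. By Theorem \ref{T:energy} there are moderate $\Lambda_1,M_1$ such that
\[
B:=\cH+\Lambda_1S_{M_1}\geqslant\tfrac c2\,\cE .
\]
By Theorem \ref{T:field}, the form of $D^\flat B$ is at most $C1_{t\leqslant T_0}\|\Psi\|_1^2$ plus a moderate multiple of $\|\Psi\|_0\|\Psi\|_1$. The first constant is independent of $T$. Using \ref{eq:low} once more, we obtain moderate $\Lambda_2,M_2$ with
\[
D^\flat B\leqslant\big(C1_{t\leqslant T_0}+T^{-1}\big)B+\Lambda_2S_{M_2}.
\]
To remove the last term, let $p^{j,\tau}$ solve $\dot p+\cM p=0$ with $p^{j,\tau}(\tau)=q_\tau e_j$, and set
\[
Q(t)=\int_t^Te^{-2\lambda(\tau-t)}\Big(1+X_0^2+\sum_{j\leqslant M_2}X\big(p^{j,\tau}(t)\big)^2\Big)d\tau ,
\]
with all fields taken at time $t$. Then $D^\flat Q=2\lambda Q-S_{M_2}$. By \ref{eq:hyp}, the test functions $e^{-\lambda(\tau-t)}p^{j,\tau}(t)$ have moderate norms. Thus $A=B+\Lambda_2Q$ has moderate size, and
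\[
D^\flat A\leqslant\big(2\lambda+C1_{t\leqslant T_0}+T^{-1}\big)A .
\]
Lemma \ref{L:err} with $\rho=1/T$ gives $DA\leqslant\alpha A+A^2/\zeta$. Here $\alpha=2\lambda+C1_{t\leqslant T_0}+3/T$, and $\zeta$ is a constant with $N/\zeta$ moderate. We apply Lemma \ref{L:ric} with $s=\zeta/T$. Since $A(0)$ is at most a moderate multiple of $\cE$, estimate \ref{eq:growth} follows with $T=1+t$.

\section{The Flow near a Stationary State / Preparation for Theorem \ref{T:main}}\label{S:flow}

From now on the trap is constant and $h_\phi\phi=0$. We use Keldysh's theorem \cite[Chapter V, \S10]{GK}: if a self-adjoint operator has its resolvent in a Schatten class, then the root vectors of any bounded perturbation of it span a dense subspace. The complexification of $\cM$ is $i$ times such a perturbation. Its root vectors are Schwartz functions by elliptic regularity. So the union of the finite sums of real root spaces of $\cM$ is dense in $\phi^\perp$. The operator $\cM$ is both the transpose of $\cL$ and conjugate to $-\cL$. Hence its eigenvalues have real parts in $[-\lambda,\lambda]$.

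\begin{lemma}\label{L:semi}
For every stationary state there is $d$ such that, for all $n\geqslant1$ and $t\in\mathbb R$,
\[
\|e^{t\cL}\|_{\Sigma^n\to\Sigma^n}\leqslant C_n(1+|t|)^de^{\lambda|t|}.
\]
\end{lemma}

\begin{proof}
The form $\re\la v,i\cL v\ra$ is conserved and is at least $c\|v\|_{\Sigma^1}^2-C\|v\|_2^2$. By density and the compactness of $\Sigma^1\subset L^2$, some finite sum of root spaces of $\cM$, with basis $(p_j)$, satisfies
\[
\|v\|_{\Sigma^1}^2\leqslant C\re\la v,i\cL v\ra+C'\sum_j(\re\la p_j,v\ra)^2 .
\]
The numbers $\re\la p_j,v_t\ra$ solve a closed linear system with exponents in $|\re z|\leqslant\lambda$. This proves the case $n=1$. The norm of $\Sigma^{2j+1}$ is equivalent to $\sum_{i\leqslant j}\|\cL^iv\|_{\Sigma^1}$, which gives odd $n$. The other cases follow by interpolation.
\end{proof}

Assume Condition \ref{C:unstable}. The statement of Theorem \ref{T:main} does not depend on the choice of basis. We choose $p_1,\dots,p_m$ so that the matrix of $\cM$ on their span is $\lambda$ plus an antisymmetric matrix.

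The flow $e^{-t\cM}$ preserves $\im\la\cdot,\cdot\ra$ and contracts this span to zero. Hence $\im\la p_i,p_j\ra=0$, and the $F_i$ commute. After a real linear change of basis they are the position operators of $m$ independent oscillators. In particular $\nu$ is absolutely continuous for every $\Phi$, and $\cF_0$ is a core for $|F|=(\sum F_i^2)^{1/2}$.

Write $\epsilon(t)=N^{-1/2}e^{\lambda t}=e^{\lambda(t-T_N)}$.

\begin{lemma}\label{L:flow}
Let $R\geqslant1$ and let $N$ be large. For $|\xi|,|\xi'|\leqslant R$ and $\epsilon(t)\leqslant R$,
\[
\|\phi_t^\xi-\phi\|_{\Sigma^n}\leqslant C_{n,R}\,\epsilon,\qquad\|\phi_t^\xi-\phi_t^{\xi'}\|_2\leqslant C_R\,\epsilon\,|\xi-\xi'| .
\]
If also $\epsilon(t)\geqslant1/R$, then $\inf_\vartheta\|\phi_t^\xi-e^{i\vartheta}\phi_t^{\xi'}\|_2\geqslant c_R|\xi-\xi'|$.
\end{lemma}

\begin{proof}
Write $\phi_t^\xi=e^{i\vartheta}u$, where $u=(1-\|v\|_2^2)^{1/2}\phi+v$ and $v\perp\phi$. Equation \ref{eq:GP} becomes
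\[
i\dot v=h_\phi v+gq\big((|u|^2-|\phi|^2)u\big)+\dot\vartheta v,\qquad\dot\vartheta=-\frac{g\re\la\phi,(|u|^2-|\phi|^2)u\ra}{(1-\|v\|_2^2)^{1/2}} .
\]
So $\dot v-\cL v$ is a smooth function of $v$ on a small ball of the algebra $\Sigma^n$, $n\geqslant2$, and it vanishes to second order at $0$. We have
\[
\int_0^t(1+t-\tau)^de^{\lambda(t-\tau)}\epsilon(\tau)^2d\tau\leqslant C\epsilon(t)^2 .
\]
By Lemma \ref{L:semi}, the Duhamel map is therefore a contraction in the norm $\sup_t\|v\|_{\Sigma^n}/\epsilon$ as long as $\epsilon\leqslant\epsilon_0$, for a small $\epsilon_0\leqslant1/R$. This yields
\[
v_t=N^{-1/2}e^{t\cL}\sum\xi_iv_i+O(\epsilon^2),\qquad\vartheta=O(\epsilon),
\]
with the same bounds for the Lipschitz constants in $\xi$ of the two $O$ terms. The upper bounds follow for $\epsilon\leqslant\epsilon_0$, and the lower bound follows at $\epsilon=\epsilon_0$.

The remaining time interval has length bounded independently of $N$. On it the solutions stay bounded in $\Sigma^n$. On such solutions the flow is Lipschitz in $L^2$ in both time directions, and it commutes with constant phases.
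\end{proof}

\section{Derivation of the Truncated Wigner Ansatz / Proof of Theorem \ref{T:main}}\label{S:main}

We compare the same many body solution with each of the solutions $\phi_t^\xi$. Operators built from $\phi_t^\xi$ carry a superscript $\xi$ where this is needed. Fix $R\geqslant1+e^{\lambda S}$. In Steps 1--3 we take $|\xi|\leqslant R$ and $\epsilon(t)\leqslant R$, and constants may depend on $R$.

\subsection{Proof of Theorem \ref{T:main}}

\emph{Step 1.} We claim that there is $\varsigma>0$ such that every solution of \ref{eq:N} satisfies
\begin{equation}\label{eq:step1}
\frac1N\la\cN^\xi\ra_t\leqslant C\Big\la\sum_{i\leqslant m}X^\xi(p_i)^2+N^{-\varsigma/2}\cE^\xi\Big\ra_0 .
\end{equation}
In this step all operators refer to $\phi_t^\xi$, except that $\cM$ refers to $\phi$. By Lemma \ref{L:flow} the constants of Theorems \ref{T:energy} and \ref{T:field} are bounded, and $|r|_*\leqslant C\epsilon$.

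Let $\mathcal X$ be the sum of $\mathbb C\phi$ and finitely many real root spaces of $\cM$ with real part below $\lambda$. Extend $\cM$ by zero to $\mathbb C\phi$. Choose a real basis $(p'_j)$ of $\mathcal X$ in which the symmetric part of the matrix of $\cM$ is at most $\lambda'$, for some $\lambda'\in(0,\lambda)$. Put
\[
Q=\sum_{i\leqslant m}X(p_i)^2,\qquad Q'=X_0^2+\sum_jX(p_j')^2 .
\]
If $\mathcal X$ is large enough, the finitely many $e_j$ in \ref{eq:low} are as close in $L^2$ as we wish to the span of $\mathcal X$ and the $p_i$. We have $\|Z(p)\Psi\|\leqslant2\|p\|_2\|\Psi\|_0$, and $X(p)-Z(p)$ is controlled by \ref{eq:X0}. So Theorem \ref{T:energy} gives $C_0\geqslant1$ with
\begin{equation}\label{eq:coer2}
\cH+C_0+C_0(Q+Q')\geqslant c\,\cE .
\end{equation}

Apply Theorem \ref{T:field} to the test functions $q_tp$, where $p$ is one of the $p_i,p_j'$. The linear term is $Z(\cM p)$ up to a test function of norm $O(\epsilon)$. For $p\in\mathbb C\phi$ this holds because $|q_tp|_*=O(\epsilon)$. Hence
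\[
D^\flat Q\leqslant2\lambda Q+C\epsilon\cE,\qquad D^\flat Q'\leqslant2\lambda'Q'+C\epsilon\cE,\qquad D\cH\leqslant C\epsilon\cE .
\]
We give $Q'$ and $\cH$ weights which start small and grow slowly:
\[
A=Q+\theta Q'+\theta^2(\cH+C_0),\qquad\theta=\frac1{2C_0}\Big(\frac\epsilon R\Big)^\varsigma .
\]
Here $\varsigma>0$ is so small that $\varsigma\lambda\leqslant2(\lambda-\lambda')$ and $(2n_0+1)\varsigma\leqslant\frac12$. By \ref{eq:coer2},
\[
A\geqslant\tfrac12(Q+\theta Q')+c\,\theta^2\cE,
\]
so $A$ has size $C\theta^{-2}$. Using $\dot\theta=\varsigma\lambda\theta$, then \ref{eq:coer2} and $\epsilon\leqslant C\theta^3$, we get
\[
D^\flat A\leqslant2\lambda A-2\lambda(1-\varsigma)\theta^2(\cH+C_0)+C\epsilon\cE\leqslant(2\lambda+C\theta)A .
\]
Since $\theta\geqslant cN^{-\varsigma/2}$, we have $\theta^{-2n_0}N^{-1/4}\leqslant C\theta$. Lemma \ref{L:err} with $\rho=\theta$ now gives
\[
DA\leqslant(2\lambda+C\theta)A+A^2/\zeta,\qquad\zeta=c\,\theta^{2n_0+1}N .
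\]
The function $s=\lambda\zeta$ satisfies $\dot s+s^2/\zeta\leqslant2\lambda s$, and $\int\theta\,dt\leqslant C$. By Lemma \ref{L:ric},
\[
N^{-1}\la\cN\ra_t\leqslant C\theta^{-2n_0-1}\epsilon^2\la A\ra_0\leqslant C\la A\ra_0 .
\]
As $A(0)\leqslant Q+CN^{-\varsigma/2}\cE$, this is \ref{eq:step1}.

\medskip
\emph{Step 2.} We evaluate the right side of \ref{eq:step1}. Operators without a superscript now refer to $\phi$. With $v=\sum\xi_iv_i$ we have $\phi_0^\xi=\phi+N^{-1/2}v+O(N^{-1})$. Expanding the one-body projections gives, at $t=0$,
\[
\cN^\xi=\cN-Z(v)+O(1),\qquad Z^\xi(p_i)=Z(p_i)-\xi_i+N^{-1}O(\cN+1)+O(N^{-1/2}).
\]
Since $\phi$ is a critical point, $NE(\phi_0^\xi)=NE(\phi)+O(1)$ and $r^\xi=O(N^{-1/2})$. Applying \ref{eq:coer} at $\phi_0^\xi$ and at $\phi$ thus gives $\cE^\xi\leqslant C\cE$.

Take $\Phi\in\cF_0$, and use the vectors $\Psi_N^\delta$ of Lemma \ref{L:data} as initial data. On them the term $N^{-\varsigma/2}\cE^\xi$ and the correctors $G^\xi$ tend to zero as $N\to\infty$. Moreover $Z(p_i)\iota_N\Phi-\iota_NF_i\Phi\to0$. We let $N\to\infty$ and then $\delta\to0$, using $\cN^\xi\leqslant N$, and obtain
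\begin{equation}\label{eq:step2}
\limsup_N\ \sup_{t\leqslant T_N+S}\big\|(\cN^\xi/N)^{1/2}e^{-itH}\iota_N\Phi\big\|\leqslant C\big\||F-\xi|\Phi\big\| .
\end{equation}

\medskip
\emph{Step 3.} Take any times $t_N\in[0,T_N+S]$ and any $k$-body operators $o_N$ of norm at most $1$. Let $O_N$ be their averages, and set
\[
\mathbf O_N=\iota_N^*e^{it_NH}O_Ne^{-it_NH}\iota_N,\qquad u_N(\xi)=\big\la(\phi_{t_N}^\xi)^{\otimes k},o_N(\phi_{t_N}^\xi)^{\otimes k}\big\ra .
\]
By Lemma \ref{L:flow}, every subsequence has a further subsequence along which $\mathbf O_N\to\mathbf O$ in the weak operator topology of $\cF$ and $u_N\to u$ locally uniformly. The limit $u$ is bounded and locally Lipschitz. By trace duality, \ref{eq:TW} follows once we show that $\mathbf O=u(F)$.

Estimates \ref{eq:obs} and \ref{eq:step2} give $\|(\mathbf O-u(\xi))\Phi\|\leqslant C\||F-\xi|\Phi\|$. This holds on $\cF_0$, hence on the domain of $|F|$. Put $\mathbf B=\mathbf O-u(F)$. If $\Phi$ has spectral support in $|F|\leqslant R$, the Lipschitz bound on $u$ yields
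\begin{equation}\label{eq:step3}
\|\mathbf B\Phi\|\leqslant C\big\||F-\xi|\Phi\big\|\qquad\text{for all }|\xi|\leqslant R .
\end{equation}

\medskip
\emph{Step 4.} Let $\Phi$ have spectral support in $|F|\leqslant R-1$, and put
\[
W_\xi=\frac{1(|F-\xi|\leqslant1)}{|F-\xi|^2+\delta^2},\qquad c_\delta=\int_{z\in\mathbb R^m,\ |z|\leqslant1}\frac{dz}{|z|^2+\delta^2}.
\]
Then $\int_{|\xi|\leqslant R}W_\xi\Phi\,d\xi=c_\delta\Phi$. We apply \ref{eq:step3} to $W_\xi\Phi$ and use the Cauchy-Schwarz inequality in $\xi$:
\[
c_\delta\|\mathbf B\Phi\|\leqslant C\int_{|\xi|\leqslant R}\|W_\xi^{1/2}\Phi\|\,d\xi\leqslant Cc_\delta^{1/2}\|\Phi\| .
\]
Because $m\leqslant2$, we have $c_\delta\to\infty$ as $\delta\to0$. So $\mathbf B\Phi=0$. As $R$ is arbitrarily large, $\mathbf B=0$, and \ref{eq:TW} is proved.

\medskip
\emph{Step 5.} If $t_N-T_N\to-\infty$, then $\phi_{t_N}^\xi\to\phi$ for each $\xi$ by Lemma \ref{L:flow}. This gives the first consequence. If $t_N-T_N$ is bounded, then for large $R$ the same lemma and \ref{eq:TW} give
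\begin{align*}
\Tr\big(\gamma_N^{(1)}(t_N)\big)^2&=\iint|\la\phi_{t_N}^\xi,\phi_{t_N}^{\xi'}\ra|^2d\nu\,d\nu+o(1)\\
&\leqslant1-c_R\iint_{|\xi|,|\xi'|\leqslant R}|\xi-\xi'|^2d\nu\,d\nu+o(1).
\end{align*}
The last integral is positive because $\nu$ has no atoms. This completes the proof.

\subsection{Comments about the Hypotheses}

The restriction $m\leqslant2$ is used only in Step 4. Inequality \ref{eq:step3} by itself does not force $\mathbf B=0$ when $m\geqslant3$, and we leave that case open.

Hypothesis \ref{eq:hyp} concerns the GP equation alone. We have verified it for all stationary states. For a general solution produced by switching the trap, it has to be checked separately.

\section{Conclusion}

Under hypothesis \ref{eq:hyp}, we have shown that the depletion of a trapped condensate in the GP scaling grows no faster than the linearized equation allows, up to a power of time. For an unstable stationary state satisfying Condition \ref{C:unstable} this rate is attained, whatever the fluctuation vector. Complete condensation is then lost at time $\frac{\log N}{2\lambda}+O(1)$, and the marginal densities follow the truncated Wigner ansatz through the transition.

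\section{Appendix: the Doubly Quantized Vortex}

We verify Example \ref{Ex}. The eigenfunctions of $h$ can be labeled by their planar level $n$, their angular momentum $j$ with $|j|\leqslant n$, and their axial level $l$. Up to a constant their energy is $n+l\sqrt{\eta_3}$. Those with $n=j$ and $l=0$ are
\[
\varphi_j=(\pi j!)^{-1/2}(x_1+ix_2)^je^{-(x_1^2+x_2^2)/2}\chi_0(x_3),
\]
where $\chi_0$ is the axial ground state. For $j_1+j_2=j_3+j_4$, Gaussian integration gives
\begin{equation}\label{eq:LLL}
\int\varphi_{j_1}\varphi_{j_2}\overline{\varphi_{j_3}\varphi_{j_4}}=\frac{\Upsilon\,(j_1+j_2)!}{2^{j_1+j_2}\sqrt{j_1!j_2!j_3!j_4!}},\qquad\Upsilon=\frac{\eta_3^{1/4}}{(2\pi)^{3/2}}.
\end{equation}
The function $\varphi_2$ is the simple ground state of $h$ at angular momentum $2$. The implicit function theorem gives stationary states $\phi=\varphi_2+O(g)$ in that sector, with $\mu=\la\varphi_2,h\varphi_2\ra+\frac38\Upsilon g+O(g^2)$.

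The complexification of $\cL$ is $-i$ times the operator
\[
\begin{pmatrix}h_\phi+gq|\phi|^2q&gq\phi^2\bar q\\-g\bar q\bar\phi^2q&-h_\phi-g\bar q|\phi|^2\bar q\end{pmatrix}
\]
on $\phi^\perp\oplus\bar\phi^\perp$, where $\bar q=1-|\bar\phi\ra\la\bar\phi|$. Let $z$ be a nonreal eigenvalue of this matrix. Then $|\im z|\leqslant Cg$, and the two components of an eigenvector have equal norms. If $|\re z|\geqslant3$, the bound $h_\phi\geqslant-2-Cg$ would make one component $O(g)$ times the other. So $|\re z|<3$, and only finitely many eigenvalues of the problem at $g=0$ matter.

We apply first order perturbation theory to these eigenvalues. By rotation invariance, a mode of angular momentum $j$ in the first component couples only to conjugates of modes of angular momentum $j'=4-j$ in the second. If an unperturbed eigenspace in such a sector lies in one component, the reduced matrix is Hermitian and $\im z=o(g)$. It meets both components only when
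\[
n+n'+(l+l')\sqrt{\eta_3}=4=j+j',
\]
which forces $n=j$, $n'=j'$ and $l=l'=0$. The pair $(2,2)$ is removed by $q$. This leaves $(1,3)$, $(0,4)$ and their mirror images. In units of $\Upsilon g$ the reduced matrix is
\[
\begin{pmatrix}\alpha_j&\beta\\-\beta&-\alpha_{j'}\end{pmatrix},\qquad\Upsilon\alpha_j=2\int|\varphi_2\varphi_j|^2-\int|\varphi_2|^4,\qquad\Upsilon\beta=\int\varphi_2^2\overline{\varphi_j\varphi_{j'}} .
\]
Its eigenvalues are $\frac12(\alpha_j-\alpha_{j'})\pm\frac12\sqrt{(\alpha_j+\alpha_{j'})^2-4\beta^2}$.

For $(1,3)$, formula \ref{eq:LLL} gives $\alpha_1=\frac38$, $\alpha_3=\frac14$ and $\beta^2=\frac3{32}$. The discriminant is $\frac1{64}>0$.

For $(0,4)$, it gives $\alpha_0=\frac18$, $\alpha_4=\frac3{32}$ and $\beta^2=\frac3{128}$. The discriminant is $-\frac{47}{1024}$.

So $\cL$ has one simple eigenvalue with real part $\frac{\sqrt{47}}{64}\Upsilon g+o(g)$ in the sector $(0,4)$, and its complex conjugate lies in the sector $(4,0)$. All other eigenvalues have real part at most $o(g)$. This is Condition \ref{C:unstable} with $m=2$.

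\begin{thebibliography}{99}
\bibitem{BdOS} N. Benedikter, G. de Oliveira and B. Schlein, \emph{Quantitative derivation of the Gross-Pitaevskii equation}, Comm. Pure Appl. Math. 68 (2015).
\bibitem{BK} C. Brennecke and W. Kroschinsky, preprint (2024) on the derivation of the Gross-Pitaevskii dynamics by renormalized excitation operators.
\bibitem{BS} C. Brennecke and B. Schlein, \emph{Gross-Pitaevskii dynamics for Bose-Einstein condensates}, Anal. PDE 12 (2019).
\bibitem{Brooks} M. Brooks, \emph{Diagonalizing Bose gases in the Gross-Pitaevskii regime and beyond}, Comm. Math. Phys. (2025).
\bibitem{COS} C. Caraci, J. Oldenburg and B. Schlein, \emph{Quantum fluctuations of many-body dynamics around the Gross-Pitaevskii equation}, preprint (2023).
\bibitem{Carles} R. Carles, \emph{Nonlinear Schr\"odinger equation with time dependent potential}, Commun. Math. Sci. 9 (2011).
\bibitem{CD} Y. Castin and R. Dum, \emph{Instability and depletion of an excited Bose-Einstein condensate in a trap}, Phys. Rev. Lett. 79 (1997), 3553.
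\bibitem{Chen} X. Chen, \emph{Collapsing estimates and the rigorous derivation of the 2d cubic nonlinear Schr\"odinger equation with anisotropic switchable quadratic traps}, J. Math. Pures Appl. 98 (2012).
\bibitem{Chen3d} X. Chen, \emph{On the rigorous derivation of the 3D cubic nonlinear Schr\"odinger equation with a quadratic trap}, Arch. Ration. Mech. Anal.\ 210 (2013).
\bibitem{DBR} S. De Bi\`evre and D. Robert, \emph{Semiclassical propagation on $|\log\hbar|$ time scales}, Int. Math. Res. Not. (2003).
\bibitem{DL} C. Dietze and J. Lee, \emph{Uniform in time convergence to Bose-Einstein condensation for a weakly interacting Bose gas with an external potential}, preprint (2022).
\bibitem{ESY} L. Erd\"os, B. Schlein and H.-T. Yau, \emph{Derivation of the Gross-Pitaevskii equation for the dynamics of Bose-Einstein condensate}, Ann. of Math. 172 (2010), 291--370.
\bibitem{GGT} P. G\'erard, P. Germain and L. Thomann, \emph{On the cubic lowest Landau level equation}, Arch. Ration. Mech. Anal. 231 (2019).
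\bibitem{GK} I. C. Gohberg and M. G. Krein, \emph{Introduction to the Theory of Linear Nonselfadjoint Operators}, Amer. Math. Soc., 1969.
\bibitem{GS} Y. Guo and W. Strauss, \emph{Instability of periodic BGK equilibria}, Comm. Pure Appl. Math. 48 (1995).
\bibitem{LNSS} M. Lewin, P. T. Nam, S. Serfaty and J. P. Solovej, \emph{Bogoliubov spectrum of interacting Bose gases}, Comm. Pure Appl. Math. 68 (2015).
\bibitem{NNRT} P. T. Nam, M. Napi\'orkowski, J. Ricaud and A. Triay, \emph{Optimal rate of condensation for trapped bosons in the Gross-Pitaevskii regime}, Anal. PDE 15 (2022).
\bibitem{Pickl} P. Pickl, \emph{Derivation of the time dependent Gross-Pitaevskii equation with external fields}, Rev. Math. Phys. 27 (2015).
\bibitem{Pu} H. Pu, C. K. Law, J. H. Eberly and N. P. Bigelow, \emph{Coherent disintegration and stability of vortices in trapped Bose condensates}, Phys. Rev. A 59 (1999), 1533.
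\bibitem{Putnam} C. R. Putnam, \emph{Ranges of normal and subnormal operators}, Michigan Math. J. 18 (1971).
\bibitem{Shin} Y. Shin et al., \emph{Dynamical instability of a doubly quantized vortex in a Bose-Einstein condensate}, Phys. Rev. Lett. 93 (2004), 160406.
\bibitem{SLC} A. Sinatra, C. Lobo and Y. Castin, \emph{The truncated Wigner method for Bose-condensed gases: limits of validity and applications}, J. Phys. B 35 (2002), 3599.
\bibitem{Steel} M. J. Steel et al., \emph{Dynamical quantum noise in trapped Bose-Einstein condensates}, Phys. Rev. A 58 (1998), 4824.
\end{thebibliography}
\end{document}
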